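\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\OO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\bx{\mathbf x}
\title[Polynomial integrals on gravitational instantons]{Nonexistence of additional polynomial integrals for the Atiyah--Hitchin metric and other gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract:} We prove that, with three classical exceptions, hyperk\"ahler gravitational instantons have no irreducible Killing tensors of any rank. In particular, the geodesic flow of the Atiyah--Hitchin metric is not integrable by integrals polynomial in momenta.

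\section{Introduction and the result}

By a {\it gravitational instanton} we mean a complete, connected, noncompact, non-flat hyperk\"ahler 4-manifold $(M,g)$ with square integrable curvature. The simplest ones are the Gibbons--Hawking metrics with distinct centres $a_1,\dots,a_k\in\R^3$:
\begin{equation}\label{GH}
g=V\,d\bx^2+V^{-1}(d\vartheta+A)^2,\qquad V=\varepsilon+\sum_{i=1}^k\frac1{|\bx-a_i|},\qquad dA=*dV,\quad \varepsilon\ge0.
\end{equation}
Another is the Atiyah--Hitchin metric, whose geodesics describe the slow motion of two monopoles \cite{AH}. Every instanton is of type ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$ \cite{SZ}.

Three cases are known to have integrable geodesic flow \cite{GM,GR}. They are Taub--NUT ($k=1$, $\varepsilon>0$), Eguchi--Hanson ($k=2$, $\varepsilon=0$) and two-centre Taub--NUT ($k=2$, $\varepsilon>0$). We call them {\it exceptional}. Valent \cite{Val} classified quadratic integrals of multi-centre metrics under additional assumptions, and pointed out that the higher degrees were open. Valent and Ben Yahia \cite{VB} singled out the integrability of the Atiyah--Hitchin flow as the main remaining problem. For the related Newtonian $n$-centre problem, see \cite{KT}. For a given metric and degree, prolongation reduces the existence of an integral to linear algebra \cite{Wolf,KM}, but this treats one degree at a time.

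Recall that a {\it Killing tensor} is a function $K$ on $T^*M$, homogeneous polynomial in momenta, with $\{H,K\}=0$, where $H=\frac12g^{ij}p_ip_j$. Killing vector fields are the case of degree one. The flow is {\it polynomially integrable} if there are four functionally independent commuting integrals polynomial in momenta.

\begin{theorem}\label{T1}
On a non-exceptional gravitational instanton, every Killing tensor is a polynomial in $H$ and Killing vector fields.
\end{theorem}

\begin{corollary}
The geodesic flow of a gravitational instanton is polynomially integrable if and only if the instanton is exceptional.
\end{corollary}

In almost all cases we prove more. A {\it conformal Killing tensor} is a function on the cone $\{H=0\}\subset T^*M\otimes\C$, homogeneous polynomial in momenta, whose bracket with $H$ vanishes on this cone.

\begin{theorem}\label{T2}
Suppose that $(M,g)$ is neither exceptional nor a metric \eqref{GH} with $k=3$, $\varepsilon=0$. Then every conformal Killing tensor is a polynomial in Killing vector fields.
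\end{theorem}

The additional exclusion is necessary, as we show in the conclusion. The proofs use the known classification of instantons, which is stated in \S\ref{spaces}.

\section{Nonexistence of the integrals}

All tensors are taken with complex coefficients. First note that conformal Killing vector fields on $M$ are Killing. Indeed, for a real field $\xi$ with $L_\xi g=2\varphi g$, Ricci-flatness gives $\nabla d\varphi=0$. A non-flat hyperk\"ahler 4-manifold has no parallel vector fields, so $\varphi$ is constant. A complete non-flat manifold has no proper infinitesimal homotheties \cite[Ch.~VI]{KN}, so $\varphi=0$.

It is therefore enough to show that the restriction of a Killing tensor $K$ to $\{H=0\}$ is a polynomial in conformal Killing fields. Then $K$ equals this polynomial plus $HK'$, where $K'$ is a Killing tensor of lower degree, and Theorem \ref{T1} follows by induction.

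We shall also see that the Killing fields of a non-exceptional instanton either span a space of dimension at most two or form the algebra $\mathfrak{sl}_2$. In the first case there are at most three independent polynomial integrals. In the second, four independent commuting functions of $H$ and the three fields would force these fields to commute. This gives the Corollary.

\subsection{The idea of the proof}
Instead of prolonging the equations degree by degree, we encode their solutions in all degrees as holomorphic tensors on the twistor space. We then show that a nontrivial solution would have more zeros than its degree allows. Restriction to covering families of curves is used for a similar purpose in \cite{HLS}.

For a complex manifold $B$ put $\cS^m(B)=H^0(B,\Sym^mT_B)$ and $\cS(B)=\bigoplus_m\cS^m(B)$. We regard these tensors as functions on $T^*B$. By Hartogs' theorem, analytic subsets of codimension two do not affect $\cS(B)$. We write $B\approx B'$ for an isomorphism outside such subsets, and we discard singular loci.

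Let $\zeta:Z\to\PP^1$ be the twistor space of $M$. The next lemma rests on the classical description of the null geodesics of a half-flat metric by $\PP T^*Z$, cf.\ \cite{LeB}.

\begin{lemma}\label{Pen}
The graded algebra of conformal Killing tensors is isomorphic to $\cS(Z)$.
\end{lemma}

\begin{proof}
The metric is real-analytic. So are conformal Killing tensors, since their equation has injective symbol. Let $M_\C$ be a small complexification of $M$, and let $\mathcal N\subset T^*M_\C$ be the 7-dimensional manifold of nonzero null covectors. The identification $M\times\PP^1=Z$ extends to a holomorphic submersion $\mu:M_\C\times\PP^1\to Z$, whose fibres are isotropic surfaces in the slices $M_\C\times\{\zeta\}$.

A null covector $p$ at $x$ annihilates exactly one of these surfaces through $x$. So $p=\mu^*\Phi(x,p)$ for a unique covector $\Phi(x,p)\in T^*Z$. The map $\Phi:\mathcal N\to T^*Z$ pulls the Liouville form back to $p\,dx|_{\mathcal N}$. The differential of the latter has rank 6, and its kernel is spanned by the geodesic spray. Hence $\Phi$ is a submersion whose fibres are the null geodesics, and $s\circ\Phi$ is a conformal Killing tensor for every $s\in\cS^m(Z)$.

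Conversely, let $K$ be a conformal Killing tensor of degree $m$. It descends locally under $\Phi$. The part of $\mathcal N$ over $M$ is embedded by $\Phi$ onto the set $\mathcal Y$ of nonzero conormal covectors of the real twistor lines. A holomorphic germ vanishing on $\mathcal Y$ is zero, because $M$ is totally real in $M_\C$. So the local descents glue to a homogeneous holomorphic function $s$ near $\mathcal Y$.

In each cotangent space, $\mathcal Y$ is a punctured plane $\{p_3=0\}$. The coefficient of $p_3^j$ in $s$ is holomorphic on $\C^2\setminus0$ and homogeneous of degree $m-j$. It is therefore a polynomial, and it vanishes for $j>m$. Thus $s\in\cS^m(Z)$.
\end{proof}

It remains to show that $\cS(Z)$ is generated by vector fields. For the three-centre ALE spaces we show this for the part coming from Killing tensors.

\subsection{The twistor spaces}\label{spaces}
Let $T$ be the total space of $\OO(2)$, with charts $(\zeta,\eta)$ and $(\tilde\zeta,\tilde\eta)=(1/\zeta,\eta/\zeta^2)$. We identify $\R^3$ with the space of real sections $a(\zeta)$, one axis being $\R\zeta$, and write $C_a=\{\eta=a(\zeta)\}$. A nonzero real section has two distinct, antipodal zeros. Hence the curves $C_a$ meet pairwise transversally, and three of them have a common point only if the points $a$ are collinear. We also use
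\begin{equation}\label{cone}
T^\circ:=T\setminus\{\eta=0\}=(\C^2\setminus0)/\pm1,\qquad \zeta=\pi_1/\pi_2,\quad \eta=\pi_2^{-2}.
\end{equation}
Given $a_1,\dots,a_k\in\R^3$, an integer $\alpha$ and a constant $\gamma$, let $U$ be the threefold
\begin{equation}\label{U}
XY=\prod_{i=1}^k(\eta-a_i(\zeta)),\qquad \tilde X=\zeta^{-\alpha}e^{\gamma\eta/\zeta}X,\quad \tilde Y=\zeta^{\alpha-2k}e^{-\gamma\eta/\zeta}Y.
\end{equation}
It has a $\C^*$-action generated by $q=X\partial_X-Y\partial_Y$. If the centres are collinear, a Euclidean motion puts them on $\R\zeta$, and $U$ carries a second field
$$v=\zeta\partial_\zeta+\eta\partial_\eta+\tfrac\alpha2X\partial_X+(k-\tfrac\alpha2)Y\partial_Y,$$
which commutes with $q$. We also write $v$ for its projection to $T$. When the centres are not collinear, $\C[q,v]$ will mean $\C[q]$. No nonzero linear combination of $q$ and $v$ vanishes on a divisor of $U$.

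We use the following published results.

\smallskip
(a) {\it Cyclic ALE and ALF spaces} are the metrics \eqref{GH} \cite{Kr,Min}. For them $Z\approx U$ with $\alpha=k$, and $\gamma=0$ exactly when $\varepsilon=0$. The field $q$ corresponds to a multiple of $\partial_\vartheta$, and $\eta=\bx(\zeta)$ on the twistor lines over $\bx$ \cite{Hit1,CC2}.

(b) {\it The other ALF spaces} are of type $D_k$, $k\ge0$; the Atiyah--Hitchin metric is $D_0$. By \cite[Theorem 1.2 and \S2]{CC2}, $Z$ is, up to $\approx$, glued from two copies of the hypersurface
\begin{equation}\label{D}
z^{-1}\Big((zy+\delta)^2+zx^2-\prod_{i=1}^k(z+b_i(\zeta)^2)\Big)=0,\qquad \delta=\prod_{i=1}^k b_i(\zeta),
\end{equation}
where $b_i\in\R^3$ and $b_i\ne\pm b_j$ for $i\ne j$. Put $z=-\eta^2$ and $X,Y=zy+\delta\pm\eta x$. Then the double cover of $\{z\ne0\}$ is, up to the sign of $Y$, the part over $T^\circ$ of a space $U$ with centres $\pm b_i$, with $\alpha=2k$ and $\gamma\ne0$.

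(c) {\it The other ALE spaces} are of type $D_k$, $k\ge4$, or $E_k$, $k=6,7,8$. Up to $\approx$, $Z$ is the family obtained from the semiuniversal deformation of the Kleinian singularity, with parameters $b_1,\dots,b_k$ in the Cartan subalgebra, by substituting real sections $b_i(\zeta)$ on which no root vanishes identically \cite{Kr,Hit2}. The differences $b_i-b_j$ are roots. For $D_k$ the family is \eqref{D}, with $x,y,z$ in $\OO(2k-2),\OO(2k-4),\OO(4)$. For $E_k$ its simultaneous resolution is $\PP^2$ blown up at the points $(b_i,b_i^3)$ of the cuspidal cubic $\eta'=\eta^3$, with the proper transform of the cubic removed \cite{Tyu}, \cite[\S5]{KaM}.

(d) {\it ALG, ALG$^*$, ALH and ALH$^*$ spaces} are, for one of their complex structures, rational elliptic surfaces with one fibre removed \cite{CC3,CV,CJL,HSVZ}.

\begin{lemma}\label{open}
In case {\rm(c)}, up to $\approx$, the space $Z$ has a Zariski open subset $U$ of the form \eqref{U} meeting all fibres. It has $k$ distinct centres and $\gamma=0$, with $\alpha=4$ for $D_k$ and $\alpha=6$ for $E_k$.
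\end{lemma}

\begin{proof}
For $E_k$ remove the line at infinity and put $X=\eta'-\eta^3\in\OO(6)$. Where the $b_i(\zeta)$ are distinct, what remains is the surface $XY=\prod(\eta-b_i)$. Over the finitely many other $\zeta$ the two families differ only along curves.

For $D_k$ write $\prod(\eta+b_i)=Q(-\eta^2)+\eta P(-\eta^2)$ and $Q(z)=\delta+zS(z)$. Then $\prod(z+b_i^2)=Q^2+zP^2$. With $y'=y-S(z)$, equation \eqref{D} becomes
$$x^2-P^2+y'(zy'+2Q)=0.$$
Substitute $x=P+\eta y'$ and $z=X-\eta^2$, so that $X\in\OO(4)$. After division by $y'$ we get
$$Xy'=-2(Q(z)+\eta P(z))=-2\prod(\eta+b_i)-2XR(X,\eta)$$
with a polynomial $R$. This is \eqref{U} with $a_i=-b_i$ and $Y=-R-y'/2$.

The inverse of the resulting morphism is $\eta=(x-P)/y'=-(zy'+2Q)/(x+P)$. So the morphism is an open embedding outside $\{y'=P=Q=0\}$. The polynomials $P,Q$ have a common zero only if $b_i(\zeta)=-b_j(\zeta)$ for some $i\ne j$. Thus this set consists of finitely many curves.
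\end{proof}

\subsection{Tensors on the surface $T$}
Let $\sigma$ be a section of $\Sym^nT_T$, possibly twisted by some $\OO(e)$. For $a\in\R^3$ use the coordinates $\zeta$, $w=\eta-a(\zeta)$, and write $\sigma=\sum_j\sigma_j(\zeta,w)p_w^jp_\zeta^{n-j}$. Put
$$\nu_a(\sigma)=\min_j\,(2\operatorname{ord}_w\sigma_j+n-j).$$
This is a valuation, independent of the chart. We say that $\sigma$ is {\it folded at} $a$ if $\nu_a(\sigma)\ge n$. Equivalently, $\sigma$ is regular on the local double cover $w=u^2$. We call $\sigma$ {\it tame} if each $\sigma_j$ has degree at most $j$ in $w$; this does not depend on $a$.

Every $s\in\cS(U)$ has a Laurent expansion into components of pure weight $N$ under $\C^*$, where $X$ has weight 1. Let $s\ne0$ have weight $N$. Write $s=q^rs'$, where $s'$ has degree $n$ and is not divisible by $q$. The set $\{X\ne0\}$ is a principal $\C^*$-bundle over $T$, so $s'|_{q=0}=X^N\sigma$ for a twisted tensor $\sigma\ne0$ on $T$. We call $\sigma$ the {\it leading term} of $s$. For $\gamma=0$ the twist is $\OO(-\alpha N)$.

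\begin{lemma}\label{fold}
If $N\ge0$ and the centre $a_i$ differs from the others, then $\nu_{a_i}(\sigma)\ge n-N$.
\end{lemma}

\begin{proof}
Near a generic point of the curve $X=Y=0$ over $C_{a_i}$ we have coordinates $\zeta,X,Y'$ with $XY'=w$. On $\{q=0\}$ we have $p_X=Y'p_w$ and $p_{Y'}=Xp_w$. Put $X=Y'=u$. Since $s'$ is regular, $u^N\sigma_j(\zeta,u^2)=O(u^j)$.
\end{proof}

\begin{proposition}\label{key}
Let $\sigma\in\cS^n(T)$ be nonzero and folded at all points of a finite set $\mathcal A\subset\R^3$. Assume that $|\mathcal A|\ge4$, or that $|\mathcal A|\ge3$ and $\sigma$ is tame. Then either $\sigma$ is constant, or $\mathcal A$ is collinear and $\sigma$ is a constant multiple of $v^n$.
\end{proposition}

\begin{proof}
Holomorphic functions on $T$ are constant, so let $n>0$.

{\it The tame case.} By an automorphism of $T$, make two of the points $\pm\zeta$. The curves $\eta=(t\zeta^2+t^{-1})/2$, $t\in\C^*$, touch $C_{\pm\zeta}$ at $\zeta=\pm1/t$. Their conormal covectors $(p_\zeta,p_\eta)=(-t\zeta,1)$ are dense in the projectivized zero set of the irreducible tensor
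\begin{equation}\label{W}
W=\zeta p_\zeta^2+2\eta p_\zeta p_\eta+\zeta p_\eta^2=\zeta^{-1}\big(v^2-(\eta^2-\zeta^2)p_\eta^2\big).
\end{equation}
This is a section of $\Sym^2T_T\otimes\OO(-2)$ with $\nu_{\pm\zeta}(W)=2$. Give $\eta$ degree 1 and $p_\eta$ degree $-1$. Then tameness means degree at most 0, and $W$ has degree exactly 0.

Let $\sigma$ be tame, folded at $\pm\zeta$, and twisted by $\OO(e)$. Its value on these covectors is a polynomial in $\zeta$ of degree at most $2n+e$. It vanishes to order $n$ at $\zeta=\pm1/t$, because there $w$ has a double zero and $p_\zeta$ (taken at fixed $w$) a simple zero. The value of $v$ is $(1-t^2\zeta^2)/2t$. So the value of $\sigma$ is $c(\zeta,t)v^n$, where $c$ is a Laurent polynomial in $t$ and has degree at most $e$ in $\zeta$.

By tameness, only the powers $t^{-n},\dots,t^n$ occur in this value. Both extreme powers occur in $v^n$, so $c$ does not depend on $t$. Hence $\sigma-c(\zeta)v^n$ is divisible by $W$. The quotient is again tame and folded at $\pm\zeta$. By induction,
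$$\sigma=\sum_jc_j(\zeta)W^jv^{n-2j}.$$
Let $a$ be a third point of $\mathcal A$. At a generic point of $C_a$, the fields $v,p_\eta$ form a basis, and $\sigma$ is even in $p_\eta$ by \eqref{W}. Since $\sigma$ is folded at $a$, it is also a multiple of $(v+\beta p_\eta)^n$, where $v+\beta p_\eta$ is tangent to $C_a$. If $a\notin\R\zeta$, then $\beta\ne0$ and all $c_j$ vanish. If $a\in\R\zeta$, then $\beta=0$ and $c_j=0$ for $j>0$. This settles the tame case.

{\it Four non-collinear points.} Regard $a_1,\dots,a_4$ as quadratic forms in $\pi=(\pi_1,\pi_2)$, and let $\Sigma\subset\PP^5$ be given by
$$u_i^2+a_i(\pi)=u_1^2+a_1(\pi),\qquad i=2,3,4.$$
It is smooth at the finitely many points with $\pi=0$. Elsewhere it is the cover of $T$ obtained by adjoining the square roots of $\eta-a_i$. Singular points lie only over triple points of the curves $C_{a_i}$, and they are nodes. There are at most four of them, since at most one triple is collinear.

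Thus $\Sigma$ is a nodal K3 surface with orbifold Euler number at least $18$. Its Ricci-flat orbifold K\"ahler metric \cite{KoT} is therefore not flat, and has holonomy $SU(2)$. The tensor $\sigma$ lifts to $\Sigma$, and by Bochner's formula the lift is parallel, as in \cite{Kob}. But $\Sym^n\C^2$ has no $SU(2)$-invariants, a contradiction.

{\it Four collinear points.} Place them on $\R\zeta$. The components of $\sigma$ under the $\C^*$-action generated by $v$ are again folded, so we may assume that $\sigma$ has pure weight.

Suppose first that the weight is zero. Write $\sigma=v^r\sigma'$, with $\sigma'$ of degree $n'$ and not divisible by $v$. Since $\nu_a(v)=1$ for $a\in\R\zeta$, the tensor $\sigma'$ is folded. Its restriction to $\{v=0\}$ is a nonzero tensor $\phi(t)\partial_t^{n'}$ in the variable $t=\eta/\zeta$, and it vanishes to order at least $n'/2$ at four finite points. The same holds at $t=\infty$. Indeed, by \eqref{cone} $\sigma'$ lifts to a tensor on $\C^2$, we have $1/t=\pi_1\pi_2$, and $\sigma'(d(\pi_1\pi_2))=O(|\pi|^{n'})$. A section of $T_{\PP^1}^{\otimes n'}$ has $2n'$ zeros, so $n'=0$ and $\sigma=cv^n$.

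The involution $\iota(\zeta,\eta)=(1/\zeta,\eta/\zeta^2)$ preserves our curves and reverses weights. For arbitrary weight we thus get $\sigma\cdot\iota^*\sigma=cv^{2n}$. Since $\{v=0\}$ is irreducible, $\sigma$ is a multiple of $v^n$.
\end{proof}

\subsection{ALE spaces}

\begin{proposition}\label{twist}
If the centres are distinct, $\gamma=0$, $\alpha\ge4$ and $2k-\alpha\ge4$, then $\cS(U)=\C[q,v]$.
\end{proposition}

\begin{proof}
Let $s\ne0$ have weight $N>0$ and leading term $\sigma$. Choose a nonzero section $h$ of $\OO((2\alpha-8)N)$ on $\PP^1$. By Lemma \ref{fold}, the tensor $h\sigma^2\prod_{i=1}^4(\eta-a_i)^N$ is untwisted and folded at four points. It vanishes along $C_{a_1}$, contrary to Proposition \ref{key}. The case $N<0$ follows by exchanging $X$ and $Y$.

So all tensors are invariant. If $s=q^rs'$ is invariant, its leading term is folded at all centres, and so equals a constant or $cv^n$. Subtracting this from $s'$ leaves a multiple of $q$, and we conclude by induction on the degree.
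\end{proof}

This proves Theorem \ref{T2} for the cyclic ALE spaces with $k\ge4$.

\smallskip
{\it Types $D$ and $E$.} By Lemma \ref{open} and Proposition \ref{twist}, any $s\in\cS^m(Z)$ is a product of linear combinations of $q$ and $v$. These are meromorphic vector fields on $Z$. We claim that none of them vanishes on a divisor. Then none of the factors of $s$ has a pole, which is what we need.

A divisor outside $U$ dominates $\PP^1$, so only multiples of $q$ could vanish on it. The bundle $K_Z\otimes\OO(4)$ is trivial. On $U$, a trivializing section is a constant multiple of $d\zeta\wedge d\eta\wedge dX/X$, because $\cS^0(U)=\C$. So $q$ is divergence-free. At a generic point of a divisor of zeros, its linear part has rank at most one and trace zero, and hence is nilpotent. The local flow of $q$ is $2\pi i$-periodic, since it is so on $U$. A circle action with a fixed point is linearizable, so $q=0$. This contradiction proves the claim.

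\smallskip
{\it Three centres.} Let $\rho$ be the distance from a fixed point of $M$. The Killing equation in degree $m$ closes at order $m+1$ \cite{Wolf}, \cite[\S2.1]{KM}:
$$\nabla^{m+1}K=\sum_{j\le m}B_j*\nabla^jK.$$
Here the $B_j$ are universal polynomials in the curvature and its derivatives, homogeneous under scaling and vanishing for flat metrics. On an ALE space $|\nabla^i\mathrm{Rm}|=O(\rho^{-6-i})$. Along minimal geodesics, the tensors $\kappa_j=\rho^{j-m}\nabla^jK$ therefore satisfy
$$\rho\kappa_j'=(j-m)\kappa_j+O(|\kappa_{j+1}|)\quad(j<m),\qquad \rho\kappa_m'=O(\rho^{-4}|\kappa|).$$
By Gronwall's inequality they are bounded, so $|K|=O(\rho^m)$.

Let $\cS_0\subset\cS(Z)$ be the graded subalgebra of tensors with this growth. It contains $q$ and $v$, and is closed under complex conjugation and under taking weight components. Since $|q|=V^{-1/2}\asymp\rho$, it is also closed under division by $q$.

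Let $s=q^rs'\in\cS_0$ be invariant, with leading term $\sigma$. For fixed $\zeta$, the null covector $d(\bx(\zeta))$ on $M$ has norm $\asymp\rho\asymp|\bx|^{1/2}$. The map $\Phi$ sends it to $d\eta-\bx'(\zeta)d\zeta$. Hence the value of $\sigma$ at $\eta=\bx(\zeta)$, $p_\zeta=-\bx'(\zeta)$, $p_\eta=1$ is $O(|\bx|^n)$ on $\R^3$. This value is an entire function of $\bx\in\C^3$. It is a polynomial, because the components of $\sigma$ homogeneous in $\eta$ of large degree are sections of negative bundles on $\PP^1$. So its degree is at most $n$, which says exactly that $\sigma$ is tame.

Proposition \ref{key} and induction show that the invariant elements of $\cS_0$ lie in $\C[q,v]$. If $s\in\cS_0$ has weight $N$, then $s\bar s$ is invariant, and so is a product of linear combinations of $q$ and $v$. Each factor defines an irreducible hypersurface in $T^*Z$. So $s$ is such a product too, up to a holomorphic function on $Z$, which is constant. Thus $\cS_0=\C[q,v]$, and Theorem \ref{T1} follows for these spaces.

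\subsection{ALF spaces}
Now $\gamma\ne0$. Let $U^\circ$ be the part of $\{X\ne0\}\subset U$ over $T^\circ$, with coordinates $\zeta,\eta,\log X$. Leading terms are defined on $U^\circ$ as before, and may be Laurent series in $\eta$.

\begin{lemma}\label{alf}
Every $s\in\cS(U^\circ)$ is $\C^*$-invariant, and its leading term has degree at most $j$ in $\eta$ in the coefficient of $p_\eta^j$.
\end{lemma}

\begin{proof}
The leading term of a component of weight $N\ne0$ would give a nonzero section of the line bundle on $\C^2\setminus0$ with transition function $\exp(N\gamma/\pi_1\pi_2)$. Its divisor extends to $\C^2$ by the Remmert--Stein theorem, so the bundle would be trivial. But $1/\pi_1\pi_2$ is a nonzero class in $H^1(\C^2\setminus0,\OO)$, and this group injects into $H^1(\C^2\setminus0,\OO^*)$.

By \eqref{U}, the invariant vector fields
\begin{equation}\label{ell}
\ell_0=p_\zeta,\qquad \ell_1=\zeta p_\zeta+\eta p_\eta+\tfrac\alpha2q,\qquad \ell_2=\zeta^2p_\zeta+2\zeta\eta p_\eta+(\alpha\zeta-\gamma\eta)q
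\end{equation}
are regular in both charts. They span $\mathfrak{sl}_2$. Their determinant is $-\gamma\eta^2$, and similarly in the second chart, so they form a frame on $U^\circ$. An invariant tensor is thus a polynomial in the $\ell_i$ whose coefficients are holomorphic functions on $T^\circ$. By \eqref{cone} and Hartogs' theorem these functions are bounded as $\eta\to\infty$. Setting $q=0$ gives the claim.
\end{proof}

{\it Cyclic spaces with $k\ge3$.} All tensors are invariant, and their leading terms are tame and folded at the centres. Proposition \ref{key} and induction give $\cS(Z)=\C[q,v]$.

\smallskip
{\it Dihedral spaces.} Let $s\in\cS(Z)$ be nonzero. Its lift to $U^\circ$ is invariant; write it as $q^rs'$, with leading term $\sigma$. We examine $\sigma$ near $\eta=0$. The field
$$\Theta=\eta q=(zy+\delta)\partial_x-x\partial_y$$
is regular on \eqref{D}. At most one $b_i$ is zero, so for generic $\zeta$ there is a point with $z=0$ and $\Theta\ne0$. Near it we can choose coordinates $\zeta,z,u$ with $\Theta=\partial_u$.

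Write $s=p_u^r\sum_is_ip_u^i$, so that $\sigma=\eta^rs_0$. The invariance $\{p_u/\sqrt z,s\}=0$ gives $\partial_us_0=0$ and $2z\,\partial_us_{i+1}=-\partial_{p_z}s_i$. Hence
$$\partial_{p_z}^js_0=(-2z)^j\partial_u^js_j.$$
So $s_0$ is a polynomial in $p_\zeta$ and $zp_z=\eta p_\eta/2$ with holomorphic coefficients. Therefore the coefficient of $p_\eta^j$ in $\sigma$ is divisible by $\eta^{r+j}$.

Comparing with Lemma \ref{alf}, we find that $r=0$ and that this coefficient equals $c_j(\zeta)\eta^j$. Thus the map $s\mapsto\sigma=s|_{q=0}$ is injective, and $\sigma$ is tame and invariant under dilations of $\eta$.

Suppose some $b_i\ne0$. By Lemma \ref{fold}, $\sigma$ is folded at $b_i$, and by dilation at all its nonzero real multiples. By Proposition \ref{key}, either $\sigma$ is constant, or all $b_i$ lie on one axis $\R\zeta$ and $\sigma=cv^n$. In the second case $\ell_1$ extends to $Z$, since it scales $x,y,z$ in \eqref{D} with weights $k-1,k-2,2$. By injectivity $s=c\ell_1^n$.

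There remains the case with no nonzero $b_i$, that is, the Atiyah--Hitchin metric and its double cover. Now $\ell_0$, $\ell_1$ and $\ell_2=2\zeta\ell_1-\zeta^2\ell_0-\gamma\Theta$ all extend to $Z$. The lift of $\sigma$ to $\C^2$ is invariant under dilations, so it is a polynomial in the fields $\pi_i\partial_{\pi_j}$. These are spanned by the $\ell_i|_{q=0}$ and $\eta p_\eta$. Moreover, $(\eta p_\eta)^2=\ell_1^2-\ell_0\ell_2$ on $\{q=0\}$.

After subtracting from $s$ a polynomial in the $\ell_i$, we may thus assume $\sigma=\eta p_\eta F(\ell)$. By injectivity,
$$s^2=(\ell_1^2-\ell_0\ell_2)F(\ell)^2.$$
The $\ell_i$ form a frame on $U^\circ$, and a nondegenerate ternary quadratic form is not a square. So $F=0$, and $\cS(Z)=\C[\ell_0,\ell_1,\ell_2]$.

\subsection{The four remaining types}
Place the complex structure from (d) at $\zeta=0$. The fibre $Z_0$ has a proper elliptic fibration $f:Z_0\to\C$, a holomorphic symplectic form $\Omega$ and a K\"ahler form $\omega$. The Kodaira--Spencer class of the twistor family at $\zeta=0$ is a nonzero multiple of $\Omega^{-1}[\omega]\in H^1(Z_0,T_{Z_0})$.

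We use standard facts on elliptic surfaces \cite{BHPV}. Since the canonical bundle of $Z_0$ is trivial, $f$ has no multiple fibres. It has a singular fibre, since the compact surface has Euler number 12 and the removed fibre has Euler number at most 10.

\begin{proposition}\label{vert}
Let $h$ be a holomorphic symmetric tensor of degree $d$ on the part of $Z$ over a disc around $\zeta=0$, tangent to the fibres of $\zeta$. If $d>0$, then $h=0$. If $d=0$, then $h$ depends only on $\zeta$.
\end{proposition}

\begin{proof}
Dividing by a power of $\zeta$, assume $h_0=h|_{Z_0}\ne0$. Over a small disc $\Delta$ of regular values we have $f^{-1}(\Delta)=(\Delta\times\C)/\Lambda$. The coordinates are $f,y$, with $\Omega=df\wedge dy$, and $\Lambda\cong\mathbb Z^2$ acts by $y\mapsto y+\lambda_j(f)$, $j=1,2$.

Infinitesimal deformations of a Stein manifold are trivial. So the formal neighbourhood of $f^{-1}(\Delta)$ in $Z$ is the quotient of the trivial family over $\C[[\zeta]]$ by two commuting automorphisms $g_1,g_2$, which reduce to these translations modulo $\zeta$.

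{\it Step 1: polynomial coordinates.} Let $\mathcal E=\OO(\Delta\times\C)$ and $\mathcal R=\OO(\Delta)[y]$. The difference operator with step $\lambda_1$ maps $\mathcal R$ onto itself with kernel $\OO(\Delta)$. Hence $H^0(\Lambda,\mathcal R)=\OO(\Delta)$ and $H^2(\Lambda,\mathcal R)=0$, while $H^1(\Lambda,\mathcal R)$ is freely generated over $\OO(\Delta)$ by the cocycle $(\lambda_1,\lambda_2)\mapsto(0,1)$. This cocycle also freely generates $H^1(\Lambda,\mathcal E)=H^1(f^{-1}(\Delta),\OO)$, and $H^0(\Lambda,\mathcal E)=\OO(\Delta)$. So
$$H^0(\Lambda,\mathcal E/\mathcal R)=H^1(\Lambda,\mathcal E/\mathcal R)=0.$$
The same holds for tensors with coefficients in $\mathcal E/\mathcal R$, since $\Lambda$ acts unipotently on the frame $\partial_f,\partial_y$.

Suppose that the $g_j$ have coefficients in $\mathcal R$ below order $\zeta^N$. Since they commute, their terms of order $\zeta^N$ form a cocycle modulo $\mathcal R$. A change of coordinates of order $\zeta^N$ removes this cocycle. By induction we may assume that all coefficients of the $g_j$ lie in $\mathcal R$. By the vanishing of $H^0$, so do the coefficients of $h$.

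We may also arrange that $g_j^*f=f+\zeta m_j(f)+O(\zeta^2)$. The cocycle $(m_1,m_2)$ represents the $f$-component of the Kodaira--Spencer class, which is a nonzero multiple of $[\iota_{\partial_y}\omega]$. Pair it with $dy$ on an elliptic fibre. By Riemann's bilinear relation, $A=\lambda_1m_2-\lambda_2m_1$ is a fixed nonzero multiple of the area of the fibre. So $A$ is a nonzero constant. In particular, the Kodaira--Spencer class is nonzero.

{\it Step 2: logarithms.} Modulo any power of $\zeta$, the $g_j$ act locally unipotently on tensors with coefficients in $\mathcal R$. Indeed, $g_j-1$ lowers the degree if $y$ has degree $1$, $\partial_y$ has degree $-1$, and $\zeta$ has a sufficiently negative degree. So $q_j=\log g_j$ are commuting formal vector fields that preserve $h$, and
$$q_j=\lambda_j\partial_y+O(\zeta),\qquad q_1\wedge q_2=\zeta(A+O(\zeta))\,\partial_y\wedge\partial_f .$$
After inverting $\zeta$ they form a frame. The coefficients of $h$ in this frame are annihilated by $q_1$ and $q_2$. Hence $h$ is a binary form of degree $d$ in $q_1,q_2$ with coefficients in $\C((\zeta))$. This settles $d=0$. Now let $d>0$.

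{\it Step 3: $\lambda_2/\lambda_1$ is not constant.} Taking the lowest order in $\zeta$ gives $h_0=F(\lambda_1,\lambda_2)\partial_y^d$, where $F\ne0$ is a binary form with constant coefficients. The field $\partial_y$ is the Hamiltonian field of $f$ and is globally defined. So $F$ is invariant under the monodromy group of $f$. This group has finite index in $SL_2(\mathbb Z)$, because the $j$-invariant is a nonconstant rational function. It has no invariant forms of positive degree, a contradiction.

{\it Step 4: $\lambda_2=\tau\lambda_1$ with constant $\tau$.} Let $f=0$ be a singular fibre. It has finite monodromy, so $\lambda=\lambda_1$ equals $f^{-\beta}$ times a unit, with $0<\beta<1$. Take $\Delta$ near $0$, and measure $y$ from a local section through a smooth point of a reduced component. Then $f,y$ are also coordinates near that point.

The field $q'=(q_2-\tau q_1)/\zeta$ commutes with $q_1$. So modulo $\zeta$ we have
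$$q_1=\lambda\partial_y,\qquad q'=A\lambda^{-1}\partial_f+\big(A\lambda'\lambda^{-2}y+b(f)\big)\partial_y .$$
These fields are independent, so $h_0$ is a nonzero form in them with constant coefficients. Let $l$ be its degree in $q'$. The coefficient of $y^l$ in $h_0(dy)$ is a nonzero constant times $\lambda^{d-l}(\lambda'/\lambda^2)^l$. This grows like $|f|^{-\beta(d-l)-(1-\beta)l}$ as $f\to0$. But $h_0(dy)$ is holomorphic at $f=y=0$, a contradiction.
\end{proof}

Let $s\in\cS^m(Z)$ be nonzero, with $m>0$. The coefficient of the highest power of $p_\zeta$ in $s$ is a tensor tangent to the fibres. By Proposition \ref{vert}, this power is $p_\zeta^m$, and its coefficient is a polynomial $c(\zeta)$ of degree at most $2m$.

Where $c\ne0$, there is a unique lift $\xi$ of $\partial_\zeta$ such that $s-c\xi^m$ has degree at most $m-2$ in $p_\zeta$. Multiply this difference by a power of $c$ and apply Proposition \ref{vert} again. It follows that $s=c\xi^m$.

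The field $\xi$ has a pole along $Z_0$, because the Kodaira--Spencer class is nonzero. So $c$ vanishes to order at least $m$ at $0$. The real structure exchanges $Z_0$ and $Z_\infty$, so the same holds at $\infty$ for $c$ as a section of $\OO(2m)$. Thus $s$ is a constant multiple of $(\zeta\xi)^m$, and $\zeta\xi$ is holomorphic because its $m$-th power is. Two holomorphic lifts of $\zeta\partial_\zeta$ coincide, by Proposition \ref{vert}. So $\cS(Z)$ is generated by at most one vector field.

All cases are now covered, and Theorems \ref{T1} and \ref{T2} and the Corollary are proved.

\section{Conclusion}

The three-centre ALE spaces must be excluded from Theorem \ref{T2}. Take the tensor \eqref{W} for the centres $a_1,a_2$, and put $w_i=\eta-a_i$. Then $\sigma=w_3W$ is untwisted and folded at all three centres. Let $\beta_i\in H^0(\PP^1,\OO(2))$ be the restriction of $\sigma(dw_i,dw_i)/w_i$ to $C_{a_i}$. With momenta taken at fixed $X/Y$, put
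$$s=\sigma-\frac{q^2}4\sum_{i=1}^3\frac{\beta_i}{w_i}.$$
In the coordinates of Lemma \ref{fold}, with momenta at fixed $X/Y'$, the functions $wp_w$, $p_\zeta$, $q$ and $wp_w^2-q^2/4w=p_Xp_{Y'}$ are regular. It follows that $s\in\cS^2(Z)$. Since $\sigma$ is not tame, $s$ is a conformal Killing tensor that does not come from any Killing tensor. For non-collinear centres, the analogue of the surface $\Sigma$ is an intersection of two quadrics, and such varieties are known to carry quadratic tensors \cite{BEHLV}.

The proof uses the global geometry of instantons. Incomplete hyperk\"ahler metrics provide further integrable examples \cite{Val,VB}, and their classification in all degrees remains open. Our results also do not exclude smooth integrals that are not polynomial in momenta.

\end{document}
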